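# The l.u.st. constants of subspaces and quotients, and a characterization of Hilbert space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Banach space all of whose subspaces and quotients have unconditional bases is isomorphic to a Hilbert space. In finite dimensions the distance to Euclidean space is bounded by a fixed power of the unconditional constants, independently of the dimension. For spaces of weak type 2, and so for weak Hilbert spaces and spaces of type 2, the hypothesis on subspaces alone is enough.

## 1. Introduction

Every subspace and every quotient of $\ell_2$ has an unconditional basis. An old problem asks whether unconditional bases in all subspaces characterize $\ell_2$ (see [KT1], [ACK]). Here we settle the self-dual form of this problem, in which quotients are allowed too. We also settle the original form within the class of spaces of weak type 2.

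We begin with the definitions. All spaces are real and all subspaces are closed. We write $\chi(X)$ for the infimum of the unconditional constants of the bases of $X$. The *l.u.st. constant* $\chi_u(X)$ of Gordon and Lewis [GL] is the infimum of the numbers $\lambda$ with the following property: the inclusion of each finite dimensional $F\subset X$ can be written as $wv$, where $v:F\to U$, $w:U\to X$, the space $U$ has a $1$-unconditional basis, and $\|v\|\|w\|\le\lambda$. If $\chi_u(X)<\infty$, then $X$ is said to have *l.u.st.*

Always $\chi_u\le\chi$, and $\chi_u$ does not increase on passing to the range of a norm one projection. In finite dimensions, $\chi_u(F^*)=\chi_u(F)$ and $\chi_u(F)\le d(F,F')\chi_u(F')$. Our main parameter is
$$\kappa(X)=\sup\{\chi_u(F);\ F\subset X,\ \dim F<\infty\}.$$
A space with a $1$-unconditional basis satisfies a *lower $2$-estimate* with constant $D$ if $(\sum\|v_i\|^2)^{1/2}\le D\|\sum v_i\|$ for all disjointly supported $v_i$. It satisfies an *upper $2$-estimate* with constant $D$ if $\|\sum v_i\|\le D(\sum\|v_i\|^2)^{1/2}$ for all such $v_i$.

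In Section 2 we show that $\kappa(X)<\infty$ forces a lower $2$-estimate. The characterization of Hilbert space follows by duality. In Section 3 we show that, when $\kappa(X)<\infty$, an upper $2$-estimate for vectors of equal norm implies the full upper $2$-estimate.

The closest earlier results are the following. Suppose that every subspace of $X$ has an unconditional basis. Then $X$ has weak cotype 2 (Johnson [J]), and every infinite dimensional subspace of $X$ contains $\ell_2$ (Komorowski and Tomczak-Jaegermann [KT1]). With the same hypothesis on quotients, these theorems show that $X$ is an $\ell_2$-saturated weak Hilbert space. Such spaces need not be Hilbertian ([E], [ACK]). Hilbert space itself was characterized by placing the hypothesis on the larger space $\ell_2(X)$, in [KT2] for l.u.st. and in [MT] for Schauder bases. For Schauder bases one cannot replace $\ell_2(X)$ by $X$, since every subspace of every quotient of a separable weak Hilbert lattice has a basis [NT].

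Our method comes from the proof by Gordon, Junge, Meyer and Reisner [GJMR] that $\chi_u(Z_2^n)\sim\log n$, which made an argument of [JLS] quantitative. A factorization through an unconditional basis writes the identity of each $2$-dimensional block as a sum of rank one operators, and these are far from being scalar. One then tests on vectors living at different scales. Each test controls most of the indices, so some index is controlled by all of them.

In $Z_2^n$ the scales are supplied by the symmetry of the space. We extract them from a single badly behaved vector (Lemma 5), and we count indices with the measure given by its squared coefficients. Related criteria for $2$-dimensional decompositions are due to Ketonen [Ke] and Borzyszkowski [B]; see also [KT1]. Khintchine's inequality is used in Lemma 3 as in [CK, Lemma 3.2]. The use of sign patterns and transversals in Section 3 is an idea of [KT1]. The regrouping of coefficients into blocks of equal norm is familiar from the study of property (H) ([P, Chapter 14], [NT]).

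We do not decide the original problem in full. Theorems 2 and 8 show that, in a counterexample, any $n$ normalized disjoint vectors would dominate the $\ell_2^n$ basis uniformly and be dominated by it up to a power of $\log n$. The remaining case seems to need other methods. Indeed, Casazza and Kalton [CK] found a non-Hilbertian Orlicz space in which every subspace with an unconditional decomposition into blocks of bounded dimension has an unconditional basis.

Unexplained notions can be found in [LT] and [P].

## 2. The lower 2-estimate

**Theorem 1.** *a) Let $X$ be an infinite dimensional space with an unconditional basis. If all subspaces and all quotients of $X$ have l.u.st., then $X$ is isomorphic to $\ell_2$. In particular, up to isomorphism, $\ell_2$ is the only infinite dimensional Banach space all of whose subspaces and quotients have unconditional bases.*

*b) If $\dim E=n$, and $\chi(F)\le\lambda$ for every subspace and every quotient $F$ of $E$, then $d(E,\ell_2^n)\le C\lambda^{37}$.*

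This will be deduced from a statement about subspaces only.

**Theorem 2.** *A space $X$ with a $1$-unconditional basis, finite or infinite, satisfies a lower $2$-estimate with constant $C\kappa(X)^9$.*

Here and below, $C$ and $c$ stand for positive absolute constants whose values may change. The parameter $D$ is always assumed to exceed a large absolute constant. We have not optimized the exponents.

We use two known theorems.

- (Figiel and Johnson [FJ].) Each $\ell_\infty^n$ has a subspace $F$ with $\chi_u(F)\ge c\sqrt n$.
- (Dvoretzky's theorem in Milman's form [MS].) Each $N$-dimensional normed space contains a $2$-isomorphic copy of $\ell_2^m$ whenever $m\le c\log N$.

**Notation.** If $x=(x_i)_{i\in I}$ is a finite family in a normed space and $b\in\mathbb R^I$, put
$$\|b\|_x=\mathbb E\Big\|\sum_{i\in I}\varepsilon_ib_ix_i\Big\|,$$
where the $\varepsilon_i$ are independent random signs.

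When a normalized $1$-unconditional basis $(e_i)$ is given, vectors and functionals are identified with their coefficient sequences. The restriction of a sequence $b$ to a set $A$ is $b_A$, and $\|b\|_2$ is the Euclidean norm. When a sequence $a$ has been fixed, the *mass* of $A$ is
$$\mu(A)=\sum_{i\in A}a_i^2.$$

**Lemma 3.** *Let $Z\subset X$ be finite dimensional, and let $(x_i^s,f_i^s)$, $i\in I$, $s=1,2,3$, be a biorthogonal system in $Z\times Z^*$. There is a partition $I=I_1\cup I_2\cup I_3$ such that, whenever $\{s,t,u\}=\{1,2,3\}$ and $b,b'\in\mathbb R^I$,*
$$\sum_{i\in I_s}|b_ib_i'|\le25\,\kappa(X)\,\big(\|b\|_{x^t}+\|b\|_{x^u}\big)\,\|b'\|_{f^s}.$$

**Proof.** Put
$$d_i^1=x_i^2-x_i^3,\qquad d_i^2=x_i^3-x_i^1,\qquad d_i^3=x_i^1-x_i^2,$$
and let $F$ be the span of all these vectors. It has one $2$-dimensional block for each $i$. Note that $\sum_sd_i^s=0$ and that $\sum_sf_i^s$ vanishes on $F$.

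A nearly optimal factorization of the identity of $F$ gives $z_k\in F$ and $z_k^*\in F^*$ such that, for $x\in F$ and $f\in Z^*$,
$$x=\sum_kz_k^*(x)z_k,\qquad \sum_k|z_k^*(x)||f(z_k)|\le\tfrac{25}{24}\kappa(X)\|x\|\|f\|.\tag{1}$$

Fix $i$ and $k$, and set $p_s=z_k^*(d_i^s)$ and $q_s=f_i^s(z_k)$. Since $p_1+p_2+p_3=0$, at least two of the $|p_s|$ are at least half of the largest one. The same holds for the $|q_s|$. Some $s$ has both properties, so
$$|p_1q_2|\le4\sum_s|p_sq_s|.$$
By (1), the sum of $p_1q_2$ over $k$ is $f_i^2(d_i^1)=1$. Hence for each $i$ there is an $s$ with
$$\sum_k|z_k^*(d_i^s)||f_i^s(z_k)|\ge\tfrac1{12}.$$
Choose one such $s$ and put $i$ in $I_s$.

The Cauchy–Schwarz inequality, and Khintchine's inequality with constant $\sqrt2$, give
$$\begin{aligned}\frac1{12}\sum_{i\in I_s}|b_ib_i'|&\le\sum_k\Big(\sum_i|b_iz_k^*(d_i^s)|^2\Big)^{1/2}\Big(\sum_i|b_i'f_i^s(z_k)|^2\Big)^{1/2}\\&\le2\,\mathbb E_\varepsilon\mathbb E_{\varepsilon'}\sum_k\Big|z_k^*\Big(\sum_i\varepsilon_ib_id_i^s\Big)\Big|\,\Big|\Big(\sum_i\varepsilon_i'b_i'f_i^s\Big)(z_k)\Big|.\end{aligned}$$
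Now apply (1) and the inequality $\|b\|_{d^s}\le\|b\|_{x^t}+\|b\|_{x^u}$. ∎

Let $X$ have a $1$-unconditional basis. We call two finite biorthogonal systems $(x_i,f_i)_{i\in I}$ and $(y_i,g_i)_{i\in I}$ *separated* if there are three disjoint sets of coordinates such that the first supports all $x_i$ and $f_i$, the second supports all $y_i$ and $g_i$, and the third supports a $2$-isomorphic copy of $\ell_2^{|I|}$.

**Corollary 4.** *Let two separated systems be given, and let $D\ge25\kappa(X)$ and $\beta>0$. There is a partition $I=I_1\cup I_2\cup I_3$ such that, for all $b,b'\in\mathbb R^I$,*
$$\sum_{i\in I_1}|b_ib_i'|\le D\big(\|b\|_y+2\beta\|b\|_2\big)\|b'\|_f,\tag{2}$$
$$\sum_{i\in I_2}|b_ib_i'|\le D\big(\|b\|_x+2\beta\|b\|_2\big)\|b'\|_g,\tag{3}$$
$$\beta\|b_{I_3}\|_2\le D\big(\|b\|_x+\|b\|_y\big).\tag{4}$$

**Proof.** Choose vectors $h_i$ supported on the third set with $\|b\|_2\le\|\sum b_ih_i\|\le2\|b\|_2$. Let $Z$ be spanned by all the $x_i,y_i,h_i$, and let $h_i^*\in Z^*$ be the coefficient functional of $h_i$. Restriction to the third set is a contraction, so $\|\sum b_ih_i^*\|\le\|b\|_2$. Apply Lemma 3 with $(\beta h_i,h_i^*/\beta)$ as the third system. ∎

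The next lemma produces the scales. It concerns spaces in which
$$\Big\|\sum_{i=1}^nv_i\Big\|\ge D^{-1}\sqrt n\,\min_i\|v_i\|\quad\text{for all $n$ and all disjoint }v_1,\dots,v_n.\tag{5}$$

**Lemma 5.** *Let a finite dimensional space with a normalized $1$-unconditional basis satisfy (5). Let $a\ge0$, $\|a\|_2=1$, $\|a\|=\delta$, and suppose that $D\delta\le\theta\le D^{-3}$. Then the support of $a$ contains pairwise disjoint nonempty sets $R$ and $B_t,B_t',B_t''$ $(t\in T)$ with the following properties.*

*a) If $J$ is one of $B_t,B_t',B_t''$, then $\theta(\mu(J)/2)^{1/2}\le\|a_J\|\le\theta\mu(J)^{1/2}$.*

*b) For each $t$, the ratio of any two of $\mu(B_t),\mu(B_t'),\mu(B_t'')$ is at most $2$. Moreover, $\sum_t\mu(B_t)\ge1/50$.*

*c) If $i\in B_t$ and $j\in B_t'$, or if $i\in B_t'$ and $j\in B_t''$, then $a_j\le a_i^{10}$.*

*d) Every normed space of dimension $|R|$ contains a $2$-isomorphic copy of the Euclidean space of dimension $\sum_t(|B_t|+|B_t'|)$.*

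**Proof.** Let the integer $N_0$ be a large absolute constant, put $N_{u+1}=2^{N_u}$, and set
$$Q_u=\{i;\ 1/N_{u+1}<a_i\le1/N_u\}.$$
These sets cover the support of $a$, because $a_i\le\delta\le1/N_0$. Those with $\mu(Q_u)<2/N_u$ have total mass at most $1/2$, and we discard them. Of the others, we keep the ones with $u$ in a single residue class modulo $4$, chosen so that their total mass is at least $1/8$. Call them *layers*.

We claim that every layer $Q=Q_u$ satisfies
$$\|a_Q\|>\theta\mu(Q)^{1/2}.\tag{6}$$
Write $N=N_u$. The layer is the union of at most $N$ classes of the form $\{i\in Q;\ 2^{-s-1}<a_i\le2^{-s}\}$. Cut each class into groups of mass between $N^{-2}$ and $2N^{-2}$, and a remainder of mass less than $N^{-2}$. The remainders have total mass at most $1/N\le\mu(Q)/2$, so there are at least $\mu(Q)N^2/4$ groups. By (5), each group $G$ satisfies
$$\|a_G\|\ge\frac{\mu(G)^{1/2}}{2D}\ge\frac1{2DN}.$$
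Applying (5) to the groups gives $\|a_Q\|\ge\mu(Q)^{1/2}/(4D^2)$, which proves (6).

Let $R$ be the last layer. Run through the other layers in increasing order of $u$ and collect them into *blocks*, closing a block $J$ as soon as $\|a_J\|\le\theta\mu(J)^{1/2}$. A closed block is the union of two sets satisfying (6), namely its last layer and the rest. One of them carries at least half of its mass. Thus every closed block satisfies a).

If $\|a_A\|\ge\theta(\mu(A)/2)^{1/2}$, then $\mu(A)\le2\delta^2/\theta^2\le2D^{-2}$. This applies to every closed block, to $R$, and to the unclosed block if there is one.

Sort the closed blocks by the dyadic interval $(2^{-s-1},2^{-s}]$ containing their mass. Within each class form consecutive triples $B_t,B_t',B_t''$, listed in their original order. At most two blocks are left over in each class, and these have total mass at most $16D^{-2}$. So the triples have total mass at least $1/8-20D^{-2}\ge1/10$. Each triple has mass at most $5\mu(B_t)$, and b) follows.

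If $i$ lies in the layer $Q_u$ and $j$ lies in a later layer, then
$$a_j\le1/N_{u+4}\le N_{u+1}^{-10}<a_i^{10}.$$
This gives c).

Finally, let $R=Q_v$. Then $|R|\ge\mu(R)N_v^2\ge2N_v$. On the other layers $a_i>1/N_{v-3}$, so together they have at most $N_{v-3}^2$ elements. Since $N_{v-3}^2\le c\log N_v$, Dvoretzky's theorem gives d). ∎

**Proof of Theorem 2.** Let $D=C\kappa(X)$ with $C$ large. If $v_1,\dots,v_n$ are disjoint and have norm at least $1$, their span is $\|\sum v_i\|$-isomorphic to $\ell_\infty^n$. By the theorem of Figiel and Johnson, $c\sqrt n\le\kappa(X)\|\sum v_i\|$. So (5) holds.

After passing to the span of finitely many normalized disjoint vectors, we may assume that $X$ is finite dimensional. It is then enough to show that $\|a\|\ge D^{-9}$ whenever $a\ge0$ and $\|a\|_2=1$. Suppose instead that $\delta=\|a\|<D^{-9}$. Apply Lemma 5 with $\theta=D^{-5}$, and let $I=\bigcup_tB_t$. We shall construct a second system indexed by $I$ and supported on the sets $B_t'$.

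Fix $t$ and drop it from the notation. Put $r=\|a_{B'}\|$. By a) and b),
$$r\ge\theta\mu(B)^{1/2}/2.$$
Choose a functional $\varphi\ge0$ of norm one, supported on $B'$, with $\varphi(a_{B'})=r$. Then $\pi(A)=\varphi(a_A)/r$ is a probability on $B'$. For $i\in B$ put $p_i=a_i^2/\mu(B)$. By c) and the bound $a_i\le\delta$, we have for all $i\in B$ and $j\in B'$
$$\pi(\{j\})\le\frac{a_j}r\le\frac{2a_i^8}{\theta}\,p_i\le\frac{p_i}4.$$

We choose disjoint sets $S_i\subset B'$, $i\in B$, one after another, so that
$$p_i/4\le\pi(S_i)\le p_i/2,\qquad\|a_{S_i}\|\le2Dr\sqrt{p_i}.\tag{7}$$
At each step the unused part of $B'$ has $\pi$-measure at least $1/2$. It therefore contains $\lfloor1/p_i\rfloor\ge1/(2p_i)$ disjoint sets satisfying the first condition in (7). By (5), one of them also satisfies the second.

Define
$$y_i=\frac{a_{S_i}}{D^3r\sqrt{p_i}},\qquad g_i=\frac{D^3\sqrt{p_i}}{\pi(S_i)}\,\varphi_{S_i}.$$
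Then
$$a_iy_i=\frac{\mu(B)^{1/2}}{D^3r}\,a_{S_i},\qquad a_ig_i=D^3\mu(B)^{1/2}\frac{p_i}{\pi(S_i)}\,\varphi_{S_i}.$$
Doing this for every $t$, we obtain a biorthogonal system $(y_i,g_i)_{i\in I}$ with
$$\|y_i\|\le2D^{-2},\qquad\|a_{B_t}\|_g\le4D^3\mu(B_t)^{1/2},\qquad\|a_I\|_y\le2D^2\delta.$$

By d), this system is separated from $(x_i,f_i)=(e_i,e_i^*)$, $i\in I$. Apply Corollary 4 with $\beta=\theta$. We test the partition at three scales.

*Single indices.* If $i\in I_1$, then (2) gives $1\le D(2D^{-2}+2D^{-5})$, which is false. So $I_1$ is empty.

*Blocks.* Taking $b=b'=a_{B_t}$ in (3) and using a), we get
$$\mu(I_2\cap B_t)\le D\cdot3\theta\cdot4D^3\mu(B_t)=12\mu(B_t)/D.$$

*The whole vector.* Taking $b=a_I$ in (4), we get
$$\mu(I_3)^{1/2}\le D^6(\delta+2D^2\delta)\le3/D.$$

Together these give $1/50\le\mu(I)\le12/D+9/D^2$, a contradiction. ∎

**Lemma 6.** *Let $(e_i)_{i\ge1}$ be a $1$-unconditional basis of $X$, and let $Y$ be the closed span of $(e_i^*)$. If every subspace of $X$ has l.u.st., then $\kappa(X)<\infty$. If every quotient of $X$ has l.u.st., then $\kappa(Y)<\infty$.*

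**Proof.** If $F'$ has codimension at most $m$ in a finite dimensional space $F$, then $F'$ is $(m+1)$-complemented in $F$. Hence $\chi_u(F)$ is bounded in terms of $m$ and $\chi_u(F')$.

So if $\kappa(X)=\infty$, then $\kappa$ is infinite on every tail of the basis. After small perturbations we find subspaces $F_n$, supported on successive finite intervals, with $\chi_u(F_n)\ge n$. Each $F_n$ is $1$-complemented in the closed span of all of them. That span therefore fails l.u.st.

If $\kappa(Y)=\infty$, choose such subspaces $F_n$ in $Y$, and let $P_n$ be the corresponding interval projections of $X$. Let $N\subset X$ be the common kernel of all functionals in $\bigcup F_n$. Since $P_nN\subset N$, each $P_n$ induces a norm one projection on $X/N$. Its range is isometric to $P_nX/P_nN=F_n^*$. Thus $X/N$ fails l.u.st. ∎

**Proof of Theorem 1.** a) Renorm $X$ so that its basis is normalized and $1$-unconditional. By Lemma 6 and Theorem 2, both $(e_i)$ and $(e_i^*)$ dominate the unit vector basis of $\ell_2$. By duality, $(e_i)$ is equivalent to that basis.

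b) There is a space $E_1$ with a $1$-unconditional basis and $d(E,E_1)\le\lambda$. Subspaces of $E^*$ are duals of quotients of $E$, so $\kappa(E_1)$ and $\kappa(E_1^*)$ are both at most $\lambda^2$. Theorem 2, applied to $E_1$ and $E_1^*$, gives $d(E_1,\ell_2^n)\le C\lambda^{36}$. ∎

## 3. The upper 2-estimate

**Definition.** For a space $X$ with a $1$-unconditional basis, let $H_n(X)$ be the supremum of $k^{-1/2}\|\sum_{i=1}^kv_i\|$ over all $k\le n$ and all disjoint $v_1,\dots,v_k$ in the unit ball. Put $H(X)=\sup_nH_n(X)$.

This constant is finite if $X$ has type 2 or Pisier's property (H). It is also finite if $X$ has weak type 2, and in particular if $X$ is a weak Hilbert space (see [P] and [CN, Proposition 1.8]).

**Theorem 7.** *A space $X$ with a $1$-unconditional basis satisfies an upper $2$-estimate with constant $C(\kappa(X)^9+H(X))^{24}$.*

*Consequently, let $X$ be an infinite dimensional space with weak type $2$ or with property (H). If every subspace of $X$ has an unconditional basis, then $X$ is isomorphic to $\ell_2$.*

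Without an assumption on $H(X)$, only a power of the logarithm is lost.

**Theorem 8.** *Let $X$ be infinite dimensional, with a $1$-unconditional basis and with $\kappa(X)<\infty$. There is a constant $M$, depending only on $\kappa(X)$, such that for all $n\ge2$ and all disjoint $v_1,\dots,v_n$,*
$$H_{n^2}(X)\le MH_n(X)\qquad\text{and}\qquad\Big\|\sum_{i=1}^nv_i\Big\|\le M(\log_2n)^M\Big(\sum_{i=1}^n\|v_i\|^2\Big)^{1/2}.$$

We shall need the Maurey–Khintchine inequality in the following form. If $X$ satisfies a lower $2$-estimate with constant $D$, then for arbitrary vectors $v_i$,
$$\mathbb E\Big\|\sum\varepsilon_iv_i\Big\|\le CD\,\Big\|\Big(\sum|v_i|^2\Big)^{1/2}\Big\|.\tag{8}$$
This is [LT, vol. II, 1.f.7 and 1.d.6], applied to the norm $\sup(\sum_k\|x_{A_k}\|^2)^{1/2}$, where the supremum runs over partitions $(A_k)$ of the coordinates. That norm is $D$-equivalent to the given one and has a lower $2$-estimate with constant $1$.

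Both theorems rest on the next lemma. The norm of $X^*$ is denoted by $\|\cdot\|_*$.

**Lemma 9.** *Let $X$ have a normalized $1$-unconditional basis, and let $D\ge25\kappa(X)$ and $0<\theta\le D^{-4}$. Let a finite set $I$ of coordinates be partitioned into sets $A_t$, and let $a_i>0$ for $i\in I$. Suppose that $(y_i,g_i)_{i\in I}$ is separated from $(e_i,e_i^*)_{i\in I}$, and that for all $i$ and $t$*
$$\|a_{A_t}\|_*\le\theta\mu(A_t)^{1/2},\qquad\|y_i\|\le1,\qquad\|a_{A_t}\|_y\le\mu(A_t)^{1/2}.$$
*Then there are sets $G_t\subset A_t$ with $\mu(G_t)\ge\mu(A_t)/2$ such that, for all $b,b'$ supported on $\bigcup_tG_t$,*
$$\sum_i|b_ib_i'|\le\big(D^5\theta\|b\|+2D^3\|b\|_2\big)\|b'\|_g.\tag{9}$$

**Proof.** Apply Corollary 4 with $x_i=D^4\theta e_i$, $f_i=e_i^*/(D^4\theta)$ and $\beta=D^2$. If $i\in I_3$, then (4) gives $D^2\le2D$, so $I_3$ is empty. By (2) with $b=b'=a_{A_t}$,
$$\mu(I_1\cap A_t)\le D(1+2D^2)D^{-4}\mu(A_t)\le\mu(A_t)/2.$$
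Take $G_t=I_2\cap A_t$. Then (9) is (3). ∎

**Proof of Theorem 7.** The second assertion follows from the first, together with Lemma 6 and Theorem 2.

Let $D=C(\kappa(X)^9+H(X))$ with $C$ large. Then $H(X)\le D$, and $X$ has a lower $2$-estimate with constant $D$. As before, we may assume that $X$ is finite dimensional, and it is enough to show that
$$K:=\max\{\|b\|;\ \|b\|_2=1\}\le D^{24}.$$

Suppose that $K>D^{24}$, and let $a\ge0$ attain the maximum. A norming functional of $a$ has Euclidean norm at most $K$ and takes the value $K$ at $a$. It must therefore be $Ka$, and so $\|a\|_*=1/K$.

The space $X^*$ satisfies (5): test a sum of disjoint functionals on the sum of disjoint unit vectors that norm them, and use $H(X)\le D$. Apply Lemma 5 to $a\in X^*$, with $\delta=1/K$ and $\theta=D^{-18}$. Put $\nu_t=\mu(B_t)^{1/2}$. In both steps below, the systems are separated because of d).

*Step 1. There are sets $G_t'\subset B_t'$, with $\mu(G_t')\ge\mu(B_t')/2$, such that*
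$$\Big\|\sum_t\nu_te_{j_t}\Big\|\ge K/D^8\quad\text{for every choice of }j_t\in G_t'.\tag{10}$$

Fix $t$, and let $m$ be the smallest $a_i$ with $i\in B_t'$. Then $m\le\delta$ and $|B_t'|\le m^{-2}$. Let $L$ be the power of $2$ with $|B_t'|\le L<2|B_t'|$.

Put $r=\|a_{B_t''}\|_*$ and $\psi=a_{B_t''}/r$. By a) and b), $r\ge\theta\nu_t/2$ and $r\ge\theta m/2$. Choose $w\ge0$, supported on $B_t''$, with $\|w\|=\psi(w)=1$. By c), the probability $\pi(A)=\psi(w_A)$ has atoms
$$\pi(\{j\})\le a_j/r\le2m^9/\theta\le m^2/4\le1/(2L).$$
Hence there are disjoint sets $S_1,\dots,S_L\subset B_t''$ with $1/(2L)\le\pi(S_l)\le1/L$.

Let $(\omega_{il})_{l\le L}$, $i\in B_t'$, be distinct rows of a Hadamard matrix of order $L$, and define
$$y_i=D^{-2}\sum_{l=1}^L\frac{\omega_{il}}{L\pi(S_l)}\,w_{S_l},\qquad g_i=D^2\sum_{l=1}^L\omega_{il}\,\psi_{S_l}.$$
This system is biorthogonal. Coordinatewise we have $|y_i|\le2D^{-2}w$. So $\|y_i\|\le1$, and (8) gives $\|a_{B_t'}\|_y\le\mu(B_t')^{1/2}$. Also,
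$$\nu_t|g_i|\le2D^2\theta^{-1}a_{B_t''}.\tag{11}$$

Do this for all $t$, and apply Lemma 9 with $A_t=B_t'$ to obtain the sets $G_t'$. Let $b=\sum_t\nu_te_{j_t}$ with $j_t\in G_t'$. By (11), $\|b\|_g\le2D^2/(\theta K)$. Then (9), with $b'=b$, gives
$$\frac1{50}\le\sum_t\nu_t^2\le\frac{2D^7\|b\|}K+\frac{4D^{23}}K.$$
The last term is less than $4/D$, and (10) follows.

*Step 2. The contradiction.* We first find, for each $t$, an injection $\sigma:B_t\to G_t'$ with
$$\Big\|\sum_{i\in B_t}a_ie_{\sigma(i)}\Big\|\le D^4\nu_t.\tag{12}$$
Now let $m$ be the smallest $a_i$ with $i\in B_t$, and let $n=\lceil m^{-2}\rceil$. By b) and c),
$$|G_t'|\ge\mu(G_t')m^{-20}\ge m^{-18}/4\ge n|B_t|.$$
So there are injections $\sigma_1,\dots,\sigma_n:B_t\to G_t'$ with disjoint ranges. Consider
$$v=\sum_{l=1}^n\sum_{i\in B_t}a_ie_{\sigma_l(i)}.$$

For fixed $i$, the $n$ terms with coefficient $a_i$ have squared Euclidean norm $na_i^2\ge1$ in total. Cut them into groups whose squared Euclidean norms lie in $[1,3]$. Since $H(X)\le D$, each group has norm at most $\sqrt3D$. There are at most $n\nu_t^2$ groups altogether, so
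$$\|v\|\le\sqrt3D^2\sqrt n\,\nu_t.$$
By the lower $2$-estimate, one of the $\sigma_l$ satisfies (12).

Apply Lemma 9 with $A_t=B_t$, $y_i=D^{-4}e_{\sigma(i)}$ and $g_i=D^4e_{\sigma(i)}^*$. Pick a point $i_t$ in each of the resulting sets $G_t$, and let $b=\sum_t\nu_te_{i_t}$. Then $\|b\|_2\le1$ and $\|b\|\le K$.

By (10) with $j_t=\sigma(i_t)$, there is $b'$, supported on the points $i_t$, with $\|b'\|_g=D^4$ and $\sum|b_ib_i'|\ge K/D^8$. Now (9) reads
$$K/D^8\le K/D^9+2D^7.$$
Thus $K\le4D^{15}$, contrary to our assumption. ∎

**Proof of Theorem 8.** Write $H_n=H_n(X)$. The first inequality implies that $H_n$ is bounded by a constant times a power of $\log_2n$. The second then follows, after enlarging $M$, from Theorem 7 applied to the span of $v_1,\dots,v_n$. So we prove the first.

Let $D=C\kappa(X)^9$ with $C$ large. We write $\lesssim$ for inequalities up to factors that depend only on $D$.

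Put $H=H_{n^2}$. Choose $N\le n^2$ normalized, disjoint, finitely supported vectors $e_1,\dots,e_N$ with $\|\sum e_i\|\ge H\sqrt N/2$. We work in the span of these vectors and a tail of the basis of $X$. By Dvoretzky's theorem, the tail provides the Euclidean subspace needed for separation. We write $1_A$ for the indicator sequence of a set $A$.

Let $\varphi\ge0$ be a norming functional of $\sum e_i$, and set
$$\Omega=\{i\le N;\ \varphi(e_i)\ge H/(4\sqrt N)\}.$$
Then $H\sqrt N/4\le\varphi(1_\Omega)\le H\sqrt{|\Omega|}$, so $|\Omega|\ge N/16$. With $k=\lfloor|\Omega|^{1/2}\rfloor\le n$, we obtain
$$\|1_\Omega\|_*\le4\sqrt N/H\le32k/H.\tag{13}$$
In particular $H\le32k$, so we may assume that $k$ is large in terms of $D$.

Partition $\Omega$ into sets $A_1,A_2,\dots$ as follows. Among the nonempty subsets of what remains that have at most $k$ elements, let $A_j$ minimize $\|1_A\|_*/|A|^{3/4}$, and call the minimum $\rho_j$. The numbers $\rho_j$ are nondecreasing and lie in $[k^{-3/4},1]$.

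For a positive functional of norm at most one, the $l$-th largest coefficient on $A_j$ is at most $l^{-3/4}/\rho_j$, by minimality. Summing over $l$ gives
$$\|1_{A_j}\|\le4k^{1/4}/\rho_j.\tag{14}$$

Let $r=\lceil(4D)^4\rceil$, and let $L$ be the power of $2$ with $k/(2r)<L\le k/r$. We show that at least $k/2$ of the sets $A_j$ have $L$ or more elements.

Suppose that $r$ of the sets have sizes in $(s/2,s]$, where $s\le L$, and that their values $\rho_j$ lie in $[\rho,2\rho]$, where $\rho$ is the value of the first of them. Their union $U$ was eligible when that first set was chosen. Since $X^*$ has an upper $2$-estimate with constant $D$,
$$\rho(rs/2)^{3/4}\le\|1_U\|_*\le2D\rho\sqrt r\,s^{3/4}.$$
This contradicts the choice of $r$. Summing over the dyadic ranges of the size and of $\rho_j$, we see that the sets with fewer than $L$ elements cover at most $2k(1+\log_2k)\le k^2/2$ points. Since $|\Omega|\ge k^2$, at least $k/2$ other sets remain.

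Let $q=\lfloor k/4\rfloor$. Take $2q$ of these larger sets in their natural order, and shrink each to exactly $L$ elements. Call the results $B_1,\dots,B_q,B_1',\dots,B_q'$. Let $\rho$ be the value belonging to the $q$-th set, and put $\theta=\rho k^{3/4}/\sqrt L$. By monotonicity of $\rho_j$ and by (14),
$$\|1_{B_t}\|_*\le\theta\sqrt L,\qquad\|1_{B_t'}\|\le8r\sqrt L/\theta.$$

Suppose first that $\theta>D^{-4}$. By (13),
$$qL\le\|1_\Omega\|_*\Big\|\sum_t1_{B_t'}\Big\|\lesssim\frac kH\,H_n\sqrt{qL},$$
and so $H\lesssim H_n$.

Now suppose that $\theta\le D^{-4}$. For each $t$ take a Hadamard matrix $(\omega_{il})$ indexed by $B_t\times B_t'$. Put $\gamma=\theta/(8rD^2\sqrt L)$ and, for $i\in B_t$,
$$y_i=\gamma\sum_{l\in B_t'}\omega_{il}e_l,\qquad g_i=\frac1{\gamma L}\sum_{l\in B_t'}\omega_{il}e_l^*.$$
By (8), Lemma 9 applies with $A_t=B_t$ and all $a_i=1$.

Let $b$ be the indicator of a set with one point in each $G_t$. Then $\|b\|\le H_n\sqrt q$, and (13) gives $\|b\|_g\lesssim\sqrt k/(\theta H)$. By (9),
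$$q\lesssim(\theta H_n+1)\sqrt q\,\frac{\sqrt k}{\theta H},$$
that is, $H\lesssim H_n+1/\theta$. Finally, $L\le\|1_{B_1}\|\|1_{B_1}\|_*\le H_n\theta L$, so $1/\theta\le H_n$. Hence $H\lesssim H_n$ in this case too. ∎

**Remark.** Let $X$ be any Banach space all of whose subspaces have l.u.st. Applying Lemma 6 and Theorem 2 to closed spans, we see that every normalized unconditional basic sequence in $X$ dominates the unit vector basis of $\ell_2$. If $X$ also has weak type 2, then by Theorem 7 every such sequence is equivalent to that basis.
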